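\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\1}{\mathbf 1}
\newcommand{\ngl}{O(N^{-\infty})}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{assu*}{Main assumption}

\title{Sharp local propagation of chaos\\ for inviscid point vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $N$ point vortices on the two-dimensional torus, with independent initial positions and no noise. We compare the law of $k$ of them with the $k$-fold product of the corresponding smooth solution of the Euler equation, and prove that the relative entropy is $O(k^2/N^2)$ on every bounded time interval, for every interaction strength. This rate is attained: for each non-constant initial density and each positive time, the relative entropy is of exact order $k^2/N^2$ throughout the range $1\le k\le N$. Earlier proofs of this rate rely on diffusion, and the rate known for inviscid vortices was $k/N$. Instead of solving a hierarchy, we expand the logarithm of the $N$-particle density in pair and triple correctors, with a remainder of order $N^{-1/2}$.
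\end{abstract}

\section{Introduction and main results}

This paper concerns the deterministic system of $N\ge2$ point vortices on $\T^2=(\R/\mathbb Z)^2$,
\begin{equation}\label{eq:ps}
\frac{\dd X^i_t}{\dd t}=\frac1{N-1}\sum_{j\ne i}K(X^i_t-X^j_t),\qquad i\in[N]\coloneqq\{1,\dots,N\}.
\end{equation}
Here $K=\nabla^\perp G$ is the Biot--Savart kernel, where $\nabla^\perp=(-\partial_2,\partial_1)$, $\Delta G=\gamma(\delta_0-1)$, and $\gamma\neq0$ is the interaction strength. The function $G$ is even, and $G(x)-\frac\gamma{2\pi}\log|x|$ is smooth near the origin. Conservation of $\sum_{i\ne j}G(X^i-X^j)$ prevents collisions. Thus \eqref{eq:ps} defines a global flow on configurations of distinct points, and this flow preserves the Lebesgue measure. The mean field limit is
\begin{equation}\label{eq:mf}
\partial_tm_t+u_t\cdot\nabla m_t=0,\qquad u_t=K\star m_t,
\end{equation}
which is the incompressible Euler equation for the vorticity $\gamma(m_t-1)$. Smooth initial data give global smooth solutions \cite{MP}.

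Let $m^{N,k}_t$ be the law of $(X^1_t,\dots,X^k_t)$, and let $m^N_t=m^{N,N}_t$. We measure propagation of chaos by the relative entropies
\[
H^k_t=H\bigl(m^{N,k}_t\big|m_t^{\otimes k}\bigr),\qquad H(\mu|\nu)=\int\log\frac{\dd\mu}{\dd\nu}\dd\mu .
\]

The convergence of \eqref{eq:ps} to \eqref{eq:mf} has been studied by many methods \cite{GHL,Schochet,Serfaty,Rosenzweig}, and the Gaussian fluctuations are described in \cite{WZZ}. The entropy method of Jabin and Z.~Wang \cite{JW} applies with or without viscosity. It shows that $H^N_t$ is bounded uniformly in $N$, and superadditivity then gives $H^k_t=O(k/N)$. To our knowledge, this is the best entropy bound available for \eqref{eq:ps}.

For diffusive particles, Lacker \cite{Lacker} discovered that superadditivity loses a full factor $k/N$, the correct order being $k^2/N^2$. His method has been developed in \cite{LLF,HCR,AL}, among other works. S.~Wang \cite{Wang} extended it to $W^{-1,\infty}$ kernels, which include the \emph{viscous} vortex model. There the entropy bound $O(k^2/N^2)$ is obtained when the viscosity is large compared with the interaction, and an $L^2$ bound is obtained for short times at any positive viscosity. All these arguments use the Laplacian to absorb the derivative lost at each level of the BBGKY hierarchy. As pointed out in \cite{Wang}, they do not apply to deterministic dynamics. The correlation estimates of \cite{DJ25} for singular kernels also require diffusion.

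Without noise, Duerinckx \cite{Duerinckx} proved optimal bounds on correlations for Newtonian particles, for smooth forces and in negative Sobolev norms. The duality method \cite{BDJ,DJ26} treats very singular forces, but does not give the sharp rate for the marginals in that generality.

In this work we show that the rate $k^2/N^2$ holds with no noise at all for the singular system \eqref{eq:ps}, and that it cannot be improved for any non-trivial initial density. The main step, an expansion of the $N$-particle density, is proved in Section~\ref{sec:exp}. The bounds on the marginals are derived in Section~\ref{sec:marg}, and auxiliary results are collected in Section~\ref{sec:tools}.

\subsection*{Main results}

\begin{assu*}
The probability density $m_0$ is smooth and strictly positive on $\T^2$, and $X^1_0,\dots,X^N_0$ are independent with law $m_0$.
\end{assu*}

\begin{thm}[Upper bound]\label{thm:upper}
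Let the main assumption hold. For every $T>0$ there is a constant $C$, depending only on $\gamma$, $m_0$ and $T$, such that for all $N\ge2$, $k\in[N]$ and $t\in[0,T]$,
\[
H^k_t\le C\,\frac{k^2}{N^2},\qquad\bigl\|m^{N,k}_t-m_t^{\otimes k}\bigr\|_{L^1}\le C\,\frac kN .
\]
\end{thm}

If $m_0$ is constant, then $H^k_t=0$ for all $t$. In every other case the entropy bound has the right order in both $k$ and $N$.

\begin{thm}[Lower bound]\label{thm:lower}
Let the main assumption hold, and suppose that $m_0$ is not constant. For every $t>0$ there are $c>0$ and $N_0$ such that for all $N\ge N_0$ and $k\in[N]$,
\[
H^k_t\ge c\,\frac{k^2}{N^2}.
\]
\end{thm}

Both theorems rest on the following description of the joint law of all the vortices. For a function $f$ of $n$ points, write
\[
U_n(f)(x^1,\dots,x^N)=\sum_{i_1,\dots,i_n\in[N]\text{ distinct}}f(x^{i_1},\dots,x^{i_n}).
\]

\begin{thm}[Expansion of the $N$-particle density]\label{thm:exp}
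Let the main assumption hold and let $T>0$. For $t\in[0,T]$ there are numbers $c_t$ and smooth symmetric functions $Q_t$, $S_t$ of two and three points, all depending on $N$, with the following properties. The functions $Q_t$ and $S_t$ have zero mean under $m_t$ in each variable, and
\[
|c_t|+|Q_t|\le C,\qquad|S_t(x,y,z)|\le C\bigl(N^{-1/2}+\diam\{x,y,z\}\bigr)^{-2}.
\]
Moreover, for every $q\in[1,\infty)$,
\[
\biggl\|\log\frac{m^N_t}{m_t^{\otimes N}}-c_t-\frac{U_2(Q_t)}{N-1}-\frac{U_3(S_t)}{(N-1)^2}\biggr\|_{L^q(m^N_t)}\le\frac{C_q}{\sqrt N}.
\]
The constants $C$ and $C_q$ do not depend on $N$ or $t$.
\end{thm}

Up to a change of variables, $Q$ and $S$ are given by the linear equations \eqref{eq:QS} below.

\subsection*{Further remarks}

\paragraph{Scope.}
No condition is placed on $\gamma$ or on $T$. Every smooth mean-zero vorticity $\omega_0$ is covered, by taking $\gamma>\|\omega_0\|_{L^\infty}$ and $m_0=1+\omega_0/\gamma$. The constants do depend on $T$, and we make no claim about uniformity in time or about the vanishing viscosity limit. It is noted in \cite{Wang} that no example on the torus was known to attain the rate $k^2/N^2$. For the inviscid model, Theorem~\ref{thm:lower} shows that every non-constant density is such an example.

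\paragraph{Why two correctors are needed.}
An error of size $\varepsilon$ in the logarithm of the $N$-particle density can move the first marginal by $\varepsilon/\sqrt N$. The accuracy $N^{-1/2}$ in Theorem~\ref{thm:exp} is therefore exactly what Theorem~\ref{thm:upper} requires. With the pair corrector alone, each dyadic scale between the interparticle distance $N^{-1/2}$ and $1$ contributes an error $N^{-1/2}$, and a logarithm is lost. The triple corrector removes this loss. We never differentiate the $N$-particle flow, and we do not need to describe the motion below the interparticle distance.

\paragraph{Sources of the method.}
We use the symmetrization of Delort and Schochet \cite{Delort,Schochet}, and the exponential estimate of \cite{JW} in the refined form given in \cite{Wang}. Correcting a product state by pair correlations is the idea behind Bogoliubov approximations of Bose gases (see \cite{NN}) and, in a different way, behind the modulated free energy \cite{BJW}. Hoeffding decompositions of the Liouville operator are central in \cite{BDJ,DJ25}. The auxiliary results of Section~\ref{sec:tools} are variants of classical arguments, which are credited there.

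\section{Proof of Theorem~\ref{thm:exp}}\label{sec:exp}

\subsection{Setup and proof outline}

Times range over $[0,T]$ and are often omitted from the notation. We write $a\lesssim b$ if $a\le Cb$, where $C$ may depend on $\gamma$, $m_0$, $T$ and on the orders of the derivatives and moments involved, but not on $N$, $k$ or $t$. Bounded values of $N$ are covered by \eqref{eq:logh} below, so we assume $N\ge16$. Set
\[
N'=N-1,\qquad\delta=N^{-1/2},\qquad\rho(x,y)=\delta+|x-y|,
\]
where $|x-y|$ is the distance on $\T^2$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ that equals $1$ near $0$ and has compact support in $[0,1)$.

\paragraph{Lagrangian coordinates.}
Let $\Psi_t$ be the flow of $u_t$. It is an area-preserving diffeomorphism that sends $m\coloneqq m_0$ to $m_t$. The points $Y^i_t=\Psi_t^{-1}(X^i_t)$ solve
\[
\frac{\dd Y^i_t}{\dd t}=\frac1{N'}\sum_{j\ne i}b_t(Y^i_t,Y^j_t),\qquad b_t(x,y)=\nabla\Psi_t(x)^{-1}\bigl(K(\Psi_tx-\Psi_ty)-u_t(\Psi_tx)\bigr).
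\]
The kernel $b$ satisfies
\begin{equation}\label{eq:b}
\nabla_x\cdot b(x,y)=0\quad\text{in distributions},\qquad\int b(x,y)\,m(\dd y)=0 .
\end{equation}
Let $M=m^{\otimes N}$, let $P_t=h_tM$ be the law of $Y_t$, and let $\ell=\log m$. Then $H^k_t$ is the entropy of the $k$-marginal of $P_t$ relative to $m^{\otimes k}$. Since the flow preserves the Lebesgue measure,
\begin{equation}\label{eq:logh}
\log h_t(Y_t)=\sum_{i\in[N]}\bigl(\ell(Y^i_0)-\ell(Y^i_t)\bigr).
\end{equation}
In particular $|\log h_t|\lesssim N$, and
\begin{equation}\label{eq:dlogh}
\frac{\dd}{\dd t}\log h_t(Y_t)=-\frac{U_2(\phi_t)(Y_t)}{N'},\qquad\phi=\Sym\bigl(b(x,y)\cdot\nabla\ell(x)\bigr),
\end{equation}
where $\Sym$ is the average over all permutations of the variables. We denote by $\pi_i$ integration of the $i$-th variable against $m$, and put $\Pi=\prod_i(I-\pi_i)$. A function is \emph{centered} if $\Pi f=f$. By \eqref{eq:b}, $\phi$ is centered.

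\paragraph{Classes of kernels.}
For a function of several points, $\nabla$ denotes the full gradient and $\bar\nabla=\sum_i\nabla_i$ denotes the derivative under simultaneous translation. For a function of two points that is smooth off the diagonal, we write $f\in\K^\alpha$ if
\[
|\nabla^i\bar\nabla^jf(x,y)|\lesssim|x-y|^{-\alpha-i}\qquad\text{for all }i,j\ge0 .
\]
We write $f\in\K^\alpha_\delta$ if $f$ is smooth and the same bounds hold with $\rho(x,y)$ in place of $|x-y|$. Put $a^{\mathrm s}(x,y)=a(x,y)+a(y,x)$.

We also need a regularized kernel,
\[
K^\delta(x)=K(x)-\gamma\,\chi(|x|/\delta)\,\frac{x^\perp}{2\pi|x|^2}.
\]
It is smooth, odd and divergence-free, and $|\nabla^iK^\delta(x)|\lesssim(\delta+|x|)^{-1-i}$. Define $b^\delta$ and $\phi^\delta$ like $b$ and $\phi$, with $K^\delta$ and $K^\delta\star m_t$ in place of $K$ and $u_t$, but with the same $\Psi_t$. Then $b^\delta$ also satisfies \eqref{eq:b}, and $\phi^\delta$ is centered.

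Near the diagonal, $z=\Psi_tx-\Psi_ty$ satisfies $|z|\asymp|x-y|$ and $|\bar\nabla^jz|+|\bar\nabla^j\partial_tz|\lesssim|x-y|$. The chain rule and the oddness of $K$ and $K^\delta$ therefore give
\begin{equation}\label{eq:classes}
b\in\K^1,\quad b^{\mathrm s},\,\phi\in\K^0,\qquad b^\delta\in\K^1_\delta,\quad(b^\delta)^{\mathrm s},\,\phi^\delta\in\K^0_\delta,
\end{equation}
and the same holds for the time derivatives. For $\phi$, and likewise for $\phi^\delta$, we have used the identity
\[
2\phi=b\cdot\bigl(\nabla\ell(x)-\nabla\ell(y)\bigr)+b^{\mathrm s}\cdot\nabla\ell(y).
\]
Moreover $b-b^\delta=J-\pi_2J$, where $J(x,y)=\nabla\Psi(x)^{-1}(K-K^\delta)(\Psi x-\Psi y)$. The kernel $J$ is supported in $\{|x-y|\lesssim\delta\}$, and $|J|\lesssim|x-y|^{-1}$, $|J^{\mathrm s}|\lesssim1$. For $a\in\{b,J\}$ and any vectors $p,p'$, we thus have
\begin{equation}\label{eq:sym}
|a(x,y)\cdot p+a(y,x)\cdot p'|\lesssim\frac{|p-p'|}{|x-y|}+|p'| .
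\end{equation}
In particular,
\begin{equation}\label{eq:phidiff}
|\phi-\phi^\delta|\lesssim\1_{|x-y|\le C\delta}+\delta .
\end{equation}

\paragraph{Moment bounds.}
We write $V=\OO(\varepsilon)$ if $\|V\|_{L^q(M)}\lesssim\varepsilon$ for every $q<\infty$. Proposition~\ref{prop:renyi} provides $\lambda>0$, independent of $N$ and $t$, such that
\begin{equation}\label{eq:renyi}
\int\bigl(h_t^{1+\lambda}+h_t^{-\lambda}\bigr)\dd M\lesssim1 .
\end{equation}
By H\"older's inequality, \emph{the meaning of $\OO$ does not change if $M$ is replaced by $P_t$}.

For a function $f$ of $n\le4$ points, let $\|f\|_*$ be the $L^2(\dd x)$ norm of
\[
x\mapsto\operatorname{ess\,sup}\bigl\{|f(x')|:|x'_i-x_i|\le\delta\text{ for all }i\bigr\}.
\]
Proposition~\ref{prop:moments} gives
\begin{equation}\label{eq:mom}
U_n(\Pi f)=\OO\bigl(N^{n/2}\|f\|_*\bigr).
\end{equation}
The left side is unchanged if $f$ is symmetrized in some of its variables, so we may do this before estimating the norm. The majorants used below change by a bounded factor when the points move by $\delta$, up to enlarging the constant in indicators such as the one in \eqref{eq:phidiff}. Their $L^2$ norms therefore control $\|\cdot\|_*$.

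For three points, let $\rho_{ij}=\rho(x_i,x_j)$, $R=\max\rho_{ij}$ and $r=\min\rho_{ij}$. The set $\{R\le s,\ r\le s'\}$ has volume $\lesssim s^2s'^2$. A dyadic decomposition then gives the following bounds for integrals over $(\T^2)^3$:
\begin{equation}\label{eq:int}
\int R^{-4}\lesssim\log N,\qquad\int R^{-4}r^{-2}\log\frac{2R}\delta\lesssim\delta^{-2},\qquad\int R^{-4}r^{-4}\lesssim\delta^{-4}.
\end{equation}

\paragraph{The correctors.}
For a function $f$ of $n$ points and a vector kernel $a$, define
\begin{align*}
B_af(x_1,\dots,x_{n+1})&=a(x_1,x_{n+1})\cdot\nabla_1f(x_1,\dots,x_n),\\
\Lambda f(x_1,\dots,x_n)&=b(x_1,x_2)\cdot\nabla_1f(x_1,\dots,x_n),\\
A_1f(y,x_2,\dots,x_n)&=-\int b(x,y)\cdot\nabla m(x)\,f(x,x_2,\dots,x_n)\dd x .
\end{align*}
Let $A_2$ be the same operator acting on the second variable, and let $A^\delta_1$ be defined with $b^\delta$ in place of $b$. By \eqref{eq:b}, these three operators preserve centering. Let $\mathcal L=\frac1{N'}\sum_{i\ne j}b(x^i,x^j)\cdot\nabla_i$ be the generator of $Y$. If $f$ is smooth, symmetric and centered, then
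\begin{equation}\label{eq:gen}
N'\mathcal LU_n(f)=nU_{n+1}(\Pi B_bf)+n(N-n)U_n(A_1f)+n(n-1)U_n(\Lambda f).
\end{equation}
Indeed, the terms in which $j$ is one of the $n$ indices of $f$ give the last term, and the others give $nU_{n+1}(B_bf)$. The function $B_bf$ has zero mean in each of $x_2,\dots,x_{n+1}$, and an integration by parts shows that $\pi_1B_bf=A_1f(x_{n+1},x_2,\dots,x_n)$. By analogy with \cite{Wang}, we call the terms involving $\Lambda$ \emph{inner} interaction terms, and those involving $B$ or $A$ \emph{outer} interaction terms.

We define $Q$ and $S$ by
\begin{equation}\label{eq:QS}
\partial_tQ+(A_1+A_2)Q=-\phi^\delta,\qquad\partial_tS=-2\Sym\Pi B_{b^\delta}Q,\qquad Q_0=0,\quad S_0=0,
\end{equation}
and set $F=U_2(Q)/N'+U_3(S)/N'^2$. We have $\Pi B_b=\Pi B_{b^\delta}+\Pi B_J$, because $B_{\pi_2J}f$ does not depend on its last variable. Hence \eqref{eq:dlogh}, \eqref{eq:gen} and \eqref{eq:QS} give
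\begin{equation}\label{eq:evol}
\frac{\dd}{\dd t}(\log h_t-F_t)(Y_t)=-\bigl(\mathcal R^{\mathrm{in}}_t+\mathcal R^{\mathrm{out}}_t\bigr)(Y_t),
\end{equation}
where
\begin{align*}
\mathcal R^{\mathrm{in}}&=\frac2{N'^2}U_2(\Lambda Q)+\frac6{N'^3}U_3(\Lambda S),\\
\mathcal R^{\mathrm{out}}&=\frac{U_2(\phi-\phi^\delta)}{N'}+\frac2{N'^2}\bigl(U_3(\Pi B_JQ)-U_2(A_1Q)\bigr)\\
&\qquad+\frac3{N'^3}\bigl(U_4(\Pi B_bS)+(N-3)U_3(A_1S)\bigr).
\end{align*}
We first estimate $Q$ and $S$. We then show that, apart from a bounded constant, both remainders are $\OO(N^{-1/2})$.

\subsection{Two lemmas on the correctors}

\begin{lem}\label{lem:Q}
The operators $A_1$, $A_2$ and $A^\delta_1$ are bounded, uniformly in $N$ and $t$, for each of the norms
\[
\|f\|_{(n)}=\max_{i+j\le n}\sup\rho^i|\nabla^i\bar\nabla^jf|
\]
on functions of two points. The corrector $Q$ is symmetric and centered, and $Q\in\K^0_\delta$.
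\end{lem}

\begin{lem}\label{lem:S}
The corrector $S$ is smooth, symmetric and centered. It satisfies
\[
|\nabla^iS|\lesssim R^{-2}r^{-i}\quad(i=0,1,2),\qquad|\bar\nabla S|\lesssim R^{-2}.
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:Q}]
It suffices to treat an operator of the form
\begin{equation}\label{eq:A}
Af(y,z)=\int\kappa(y,x)f(x,z)\dd x=\int\kappa(y,y+w)f(y+w,z)\dd w,\qquad\kappa\in\K^1 .
\end{equation}
The second expression shows that $\bar\nabla$ acts by the Leibniz rule on $\kappa$ and $f$, and $\bar\nabla\kappa$ is again in $\K^1$. Since $\nabla_z=\bar\nabla-\nabla_y$, we only have to prove that $|\nabla_y^iAf|\lesssim\rho^{-i}\|f\|_{(i)}$.

Fix a point at which $\rho(y,z)=s$. Keeping $s$ frozen, split $\kappa$ with the cutoff $\chi(4|x-y|/s)$. For the part near $x=y$, use the second expression in \eqref{eq:A}. The derivatives fall either on $\kappa$, as $\bar\nabla$, or on $f$, at points where $\rho\ge3s/4$. For the other part, use the first expression. The derivatives then fall on the truncated kernel, and the result is $\lesssim s^{-i}|x-y|^{-1}$. In both cases the integrand is $\lesssim s^{-i}\|f\|_{(i)}|x-y|^{-1}$, which proves the bound.

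The equation for $Q$ is thus a linear ODE in $C^n$ for every $n$. By \eqref{eq:classes} and Gr\"onwall's lemma, $\|Q\|_{(n)}\lesssim1$. The equation preserves symmetry and centering.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:S}]
Write $a=b^\delta$. We have $\Pi B_aQ=B_aQ-(A^\delta_1Q)(x_3,x_2)$. The last term is in $\K^0_\delta$, so it satisfies the required bounds. It remains to estimate $\Sym B_aQ$.

Put $a_{ij}=a(x_i,x_j)$ and $q_{ij}=(\nabla_1Q)(x_i,x_j)$. Both kernels are in $\K^1_\delta$, and $q_{12}+q_{21}=\bar\nabla Q(x_1,x_2)$ by symmetry of $Q$. Therefore
\begin{align*}
6\Sym B_aQ&=(a_{13}-a_{23})\cdot q_{12}+a_{12}\cdot(q_{13}-q_{23})\\
&\quad+a_{23}\cdot\bar\nabla Q(x_1,x_2)+a^{\mathrm s}_{12}\cdot q_{23}+a_{32}\cdot q_{31}+a_{31}\cdot q_{32}.
\end{align*}
By symmetry, it is enough to consider a point at which $\rho_{12}=r$. Then $\rho_{13},\rho_{23}\ge R/2$, so the $i$-th derivatives of the terms on the second line are $\lesssim R^{-2}r^{-i}$.

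The two differences on the first line are $\lesssim rR^{-2}$. This is immediate if $r\ge R/4$. Otherwise it follows from the mean value theorem on the segment from $x_1$ to $x_2$, along which $\rho(\cdot,x_3)\ge R/4$. For $i\ge1$, the $i$-th derivatives of these differences are $\lesssim R^{-1-i}\le r^{1-i}R^{-2}$. They are multiplied by $q_{12}$ and $a_{12}$, whose $i$-th derivatives are $\lesssim r^{-1-i}$. This gives $|\nabla^i\Sym B_aQ|\lesssim R^{-2}r^{-i}$.

Finally, $\bar\nabla B_aQ=B_{\bar\nabla a}Q+B_a\bar\nabla Q$. The kernels $\bar\nabla a$ and $\bar\nabla Q$ have all the properties of $a$ and $Q$ that we used, so $|\bar\nabla\Sym B_aQ|\lesssim R^{-2}$. Integration in time concludes the proof.
\end{proof}

\subsection{Control of the inner interaction terms}

Let $f=Q$ with $n=2$, or $f=S$ with $n=3$. Let $g$ be the symmetrization of $\Lambda f$ in $(x_1,x_2)$. It has zero mean in $x_3$ when $n=3$, so in both cases
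\begin{equation}\label{eq:hoeff}
\begin{aligned}
U_n(\Lambda f)&=U_n(\Pi g)+2(N-n+1)\,U_{n-1}(\Pi\pi_1g)\\
&\quad+(N-n+1)(N-n+2)\,U_{n-2}(\pi_1\pi_2g).
\end{aligned}
\end{equation}
Here integrated variables are dropped, and $U_0$ is the identity on constants. When $|x_1-x_2|\ge\delta$, we bound $g$ directly. When $|x_1-x_2|<\delta$, we use \eqref{eq:sym} with $p=(\nabla_1f)(x_1,x_2,\dots)$ and $p'=(\nabla_1f)(x_2,x_1,\dots)$, together with the bounds on $\nabla^2f$. This gives
\begin{equation}\label{eq:g}
|g|\lesssim\rho_{12}^{-2}\quad\text{if }f=Q,\qquad|g|\lesssim\rho_{12}^{-1}R^{-2}r^{-1}\quad\text{if }f=S .
\end{equation}

\paragraph{The pair corrector.}
By \eqref{eq:g}, $\|g\|_*\lesssim\delta^{-1}$. We claim that $\pi_1g$ is bounded. First,
\[
\pi_1\Lambda Q(y)=-\int b(x,y)\cdot\nabla m(x)\,Q(x,y)\dd x
\]
is bounded. Next,
\[
b(x,y)\cdot\nabla_xQ=b(x,y)\cdot\bar\nabla Q-b^{\mathrm s}(x,y)\cdot\nabla_yQ+b(y,x)\cdot\nabla_yQ .
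\]
The first two terms on the right are $\lesssim|x-y|^{-1}$, and the integral of the third against $m(\dd y)$ is $\pi_1\Lambda Q(x)$. So $\pi_2\Lambda Q$ is bounded as well, which proves the claim. By \eqref{eq:hoeff} and \eqref{eq:mom}, $N^{-2}U_2(\Lambda Q)$ is a bounded constant plus
\[
\OO\bigl(N^{-1}\delta^{-1}+N^{-1/2}\bigr)=\OO(N^{-1/2}).
\]

\paragraph{The triple corrector.}
By \eqref{eq:g} and \eqref{eq:int}, $\|g\|_*\lesssim\delta^{-2}$. To estimate $\pi_1g$, put $s=\rho_{23}$. We use $r^{-1}\le\rho_{12}^{-1}+\rho_{13}^{-1}+s^{-1}$ and $R\gtrsim s+\rho_{1j}$ for $j=2,3$, and find
\[
|\pi_1g|\lesssim\int\frac{\rho_{12}^{-2}+\rho_{13}^{-2}+s^{-1}\rho_{12}^{-1}}{R^2}\dd x_1\lesssim s^{-2}\log\frac{2s}\delta .
\]
Hence $\|\pi_1g\|_*\lesssim\delta^{-1}$. The function $\pi_1\pi_2g=\pi_1\pi_2\Lambda S$ is centered. After an integration by parts in $x_1$, it is bounded by a constant times
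\[
\iint|x_1-x_2|^{-1}R^{-2}\dd x_1\dd x_2\le\iint|x_1-x_2|^{-3/2}|x_1-x_3|^{-3/2}\dd x_1\dd x_2\lesssim1 .
\]
Therefore
\[
N^{-3}U_3(\Lambda S)=\OO\bigl(N^{-3/2}\delta^{-2}+N^{-1}\delta^{-1}+N^{-1/2}\bigr)=\OO(N^{-1/2}).
\]

\subsection{Control of the outer interaction terms}

By \eqref{eq:mom}, to prove $\mathcal R^{\mathrm{out}}=\OO(N^{-1/2})$ it suffices to show that
\begin{gather*}
\|\phi-\phi^\delta\|_*\lesssim\delta,\qquad\|A_1Q\|_*+\|A_1S\|_*+\|\Sym B_JQ\|_*\lesssim1,\\
\|\Sym B_JS\|_*+\|\Sym B_{b^\delta}S\|_*\lesssim\delta^{-1}.
\end{gather*}
The first bound follows from \eqref{eq:phidiff}, and $A_1Q$ is bounded by Lemma~\ref{lem:Q}. Since $R^{-2}\le\rho_{12}^{-3/2}\rho_{23}^{-1/2}$,
\[
|A_1S(y,x_2,x_3)|\lesssim\rho_{23}^{-1/2}\int|x-y|^{-1}\rho(x,x_2)^{-3/2}\dd x\lesssim\rho_{23}^{-1/2}\rho(y,x_2)^{-1/2},
\]
which is bounded in $L^2$.

\paragraph{The singular part.}
Symmetrize $B_JQ$ and $B_JS$ in their first and last variables, and apply \eqref{eq:sym}. The results are bounded respectively by
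\[
C\,\1_{|x_1-x_3|\le C\delta}\,\rho_{12}^{-2}\qquad\text{and}\qquad C\,\1_{|x_1-x_4|\le C\delta}\,R^{-2}r^{-2},
\]
where $R$ and $r$ refer to $(x_1,x_2,x_3)$. The $L^2$ norms of these functions are $\lesssim\delta\cdot\delta^{-1}$ and $\lesssim\delta\cdot\delta^{-2}$, as required.

\paragraph{The regular part.}
Write $y=x_4$ and $\rho_i=\rho(x_i,y)$. The symmetrization of $B_{b^\delta}S$ in its first three variables is one third of
\[
\sum_{i=1}^3b^\delta(x_i,y)\cdot\nabla_iS=\sum_{i=2}^3\bigl(b^\delta(x_i,y)-b^\delta(x_1,y)\bigr)\cdot\nabla_iS+b^\delta(x_1,y)\cdot\bar\nabla S .
\]
If $\rho_1\le4R$, we estimate the left side term by term. If $\rho_1>4R$, we use the right side, in which the differences are $\lesssim R\rho_1^{-2}$. In both cases the expression is bounded by
\[
\frac C{R^2}\sum_{i=1}^3\biggl(\frac R{r\rho_i(R+\rho_i)}+\frac1{\rho_i}\biggr).
\]
The integral in $y$ of the square of this majorant is $\lesssim R^{-4}\bigl(r^{-2}\log(2R/\delta)+\log N\bigr)$. By \eqref{eq:int}, its integral in the remaining variables is $\lesssim\delta^{-2}+\log^2N\lesssim\delta^{-2}$.

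\subsection{Conclusion of the proof}

Let $\mathcal R=\mathcal R^{\mathrm{in}}+\mathcal R^{\mathrm{out}}$. We have shown that $|\E_M\mathcal R_s|\lesssim1$ and $\mathcal R_s-\E_M\mathcal R_s=\OO(N^{-1/2})$. Put
\[
c_t=-\int_0^t\E_M\mathcal R_s\dd s,\qquad Z_t=\log h_t-c_t-F_t .
\]
By \eqref{eq:evol} and Minkowski's inequality,
\[
\|Z_t\|_{L^q(P_t)}\le\int_0^t\|\mathcal R_s-\E_M\mathcal R_s\|_{L^q(P_s)}\dd s\lesssim N^{-1/2}.
\]
Thus
\begin{equation}\label{eq:exp}
\log h=c+\frac{U_2(Q)}{N'}+\frac{U_3(S)}{N'^2}+Z,\qquad Z=\OO(N^{-1/2}).
\end{equation}
Composing $Q_t$ and $S_t$ with the bi-Lipschitz map $\Psi_t^{-1}$ in each variable gives Theorem~\ref{thm:exp}. \qed

\section{Marginal entropies}\label{sec:marg}

We fix $t$, stay in Lagrangian coordinates, and regard $x^1,\dots,x^N$ as random variables. Let $\G_k=\sigma(x^1,\dots,x^k)$. The notation $\ngl$ stands for a quantity that is $O(N^{-p})$ for every $p$, uniformly in $k$ and $t$. The remainder $Z$ is a symmetric function, and $|Z|\lesssim N^2$ because $|\log h|\lesssim N$, $|Q|\lesssim1$ and $|S|\lesssim N$.

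\subsection{Two lemmas on conditional laws}

The terms of $F$ that contain $x^N$ add up to $D(x^N)$, where
\[
D(x)=\frac2{N'}\sum_{j<N}Q(x,x^j)+\frac3{N'^2}\sum_{\substack{i,j<N\\i\ne j}}S(x,x^i,x^j).
\]
We have $|D|\lesssim N$. Lemma~\ref{lem:S} gives $\|S(x,\cdot,\cdot)\|_*^2\lesssim\log N$. Hence $D(x)=\OO(N^{-1/2})$ uniformly in $x$, by Proposition~\ref{prop:moments}.

Let $\bar P=(\pi_Nh)M$ be the law obtained from $P$ by resampling $x^N$ independently according to $m$. By Jensen's inequality and \eqref{eq:renyi}, all $\OO$ bounds also hold in $L^q(\bar P)$. The function $f=h/\pi_Nh=\dd P/\dd\bar P$ is the conditional density of $x^N$ given $\G_{N-1}$, with respect to $m$.

\begin{lem}\label{lem:stein}
There is a function $\hat f$ such that $\pi_N\hat f=1$, $e^{-2}\le\hat f\le e^2$ and $\|f-\hat f\|_{L^1(\bar P)}=\ngl$. Moreover, if $|\varphi|\lesssim N$ and $\pi_N\varphi=0$, then
\begin{equation}\label{eq:stein}
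\E_P\varphi=\E_{\bar P}[\varphi D(x^N)]+\E_P[\varphi Z]+O\bigl(N^{-1}\|\varphi\|_{L^{3/2}(\bar P)}\bigr)+\ngl .
\end{equation}
\end{lem}

\begin{proof}
Let $g=D(x^N)+Z$, so that $g=\OO(N^{-1/2})$ and $f=e^g/\pi_Ne^g$. Put $\hat g=g\1_{|g|\le1}$ and $\hat f=e^{\hat g}/\pi_Ne^{\hat g}$.

For fixed $x^1,\dots,x^{N-1}$, the probability measures $fm$ and $\hat fm$ are proportional on $\{|g|\le1\}$. Their $L^1$ distance is therefore at most twice the sum of their masses on $\{|g|>1\}$. It follows that
\[
\|f-\hat f\|_{L^1(\bar P)}\le2P(|g|>1)+2e^2\bar P(|g|>1)=\ngl .
\]
Since $|g-\hat g|\le g^2$, Taylor's formula gives $\hat f=1+g-\pi_Ng+\OO(N^{-1})$. Under $\bar P$, the function $\varphi$ is orthogonal to $1-\pi_Ng$. By H\"older's inequality,
\[
\E_P\varphi=\E_{\bar P}[\varphi\hat f]+\ngl=\E_{\bar P}[\varphi g]+O\bigl(N^{-1}\|\varphi\|_{L^{3/2}(\bar P)}\bigr)+\ngl .
\]
Finally, $\E_P[\varphi Z]-\E_{\bar P}[\varphi Z]=\E_{\bar P}[\varphi Z(\hat f-1)]+\ngl$, and $Z(\hat f-1)=\OO(N^{-1})$.
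\end{proof}

Let $f_k(x)$ and $\hat f_k(x)$ be the conditional expectations under $P$, given $\G_k$, of $f$ and $\hat f$ evaluated at $x^N=x$. By exchangeability, $f_k$ is the conditional density of $x^j$ given $\G_k$, for any $j>k$. We have
\[
e^{-2}\le\hat f_k\le e^2,\qquad\E_P\|f_k-\hat f_k\|_{L^1(m)}=\ngl .
\]
Call $\varphi$ a \emph{$k$-test function} if it is a function of one point that depends measurably on $\G_k$ and is bounded by a fixed power of $N$. Write $\|\varphi\|^2=\E_P\int\varphi^2\dd m$. For $j>k$, the last display gives
\begin{equation}\label{eq:compare}
e^{-2}\|\varphi\|^2-\ngl\le\E_P\,\varphi(x^j)^2\le e^2\|\varphi\|^2+\ngl .
\end{equation}

The next lemma shows that a symmetric random variable is only weakly correlated with any single particle.

\begin{lem}\label{lem:bessel}
Let $k\le N/2$, and let $V$ be a random variable with $|V|\lesssim N^2$.
\begin{enumerate}
\item Suppose that $V$ is symmetric in $x^{k+1},\dots,x^{N-1}$, and that $\varphi$ is a $k$-test function with $\int\varphi\dd m=0$. Then
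\[
\bigl|\E_P[V\varphi(x^{k+1})]\bigr|\lesssim N^{-1/2}\|V\|_{L^4(P)}\|\varphi\|+\ngl .
\]
\item Suppose that $V$ is symmetric in $x^1,\dots,x^{N-1}$. Then
\[
\Var_P\bigl(\E_P[V|\G_k]\bigr)\lesssim\frac kN\|V\|^2_{L^4(P)}+\ngl .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For the first claim, let $n=N-1-k\ge N/4$, and let $j$ range over $k<j<N$. Write
\[
\sum_j\varphi(x^j)=\Xi\,\Sigma,\qquad\Sigma^2=\sum_j\varphi(x^j)^2+n\int\varphi^2\dd m,
\]
with $\Xi=0$ if $\Sigma=0$. Under $M$, conditionally on $\G_k$, the variables $\varphi(x^j)$ are i.i.d.\ with mean zero. Proposition~\ref{prop:self} thus gives $\Xi=\OO(1)$. By exchangeability and H\"older's inequality,
\[
\bigl|\E_P[V\varphi(x^{k+1})]\bigr|=\frac1n\bigl|\E_P[V\,\Xi\,\Sigma]\bigr|\le\frac1n\|V\|_{L^4(P)}\|\Xi\|_{L^4(P)}\|\Sigma\|_{L^2(P)}.
\]
The claim follows, since $\E_P\Sigma^2\lesssim n\|\varphi\|^2+\ngl$ by \eqref{eq:compare}.

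For the second claim, fix $l<k$. Write the martingale increment $\E_P[V|\G_{l+1}]-\E_P[V|\G_l]$ as $\psi(x^{l+1})$, where $\psi$ is an $l$-test function. Put $V'=V-\E_P[V|\G_l]$ and $\varphi=\psi-\int\psi\dd m$. Then
\[
\E_P\,\psi(x^{l+1})^2=\E_P[V'\varphi(x^{l+1})]\lesssim N^{-1/2}\|V\|_{L^4(P)}\|\psi\|+\ngl
\]
by the first claim. With \eqref{eq:compare}, this gives $\E_P\,\psi(x^{l+1})^2\lesssim N^{-1}\|V\|^2_{L^4(P)}+\ngl$. We conclude by summing over $0\le l<k$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

The $L^1$ bound follows from the entropy bound by Pinsker's inequality. By \eqref{eq:renyi}, $H^k\le H^N\lesssim1$, which is enough for $k>N/2$. For $0\le k\le N/2$, define
\[
a_k=\|\hat f_k-1\|,\qquad\beta^2=\int\bigl(\E_PD(x)\bigr)^2m(\dd x).
\]
The function $\Phi(v)=v\log v-v+1$ satisfies $\Phi(v)\le(v-1)^2$. Since $|\log f_k|\lesssim N$, we also have $|\Phi(f_k)-\Phi(\hat f_k)|\lesssim N|f_k-\hat f_k|$. With the convention $H^0=0$, the chain rule for entropy gives
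\begin{equation}\label{eq:chain}
H^{k+1}-H^k=\E_P\int\Phi(f_k)\dd m\le a_k^2+\ngl .
\end{equation}
It is therefore enough to prove that $a_k\lesssim\sqrt{k+1}/N$.

\medskip\noindent\emph{Step 1: Reduction to the mean of $D$.}
Apply \eqref{eq:stein} with $\varphi=\hat f_k(x^N)-1$. The left side equals $a_k^2+\ngl$, and $\|\varphi\|_{L^{3/2}(\bar P)}\le a_k$. Since $Z$ is symmetric, the first part of Lemma~\ref{lem:bessel} gives $|\E_P[\varphi Z]|\lesssim a_k/N+\ngl$. The second part, applied to $V=D(x)$, gives
\[
\E_{\bar P}[\varphi D(x^N)]=\int\E_P\Bigl[\bigl(\hat f_k(x)-1\bigr)\E_P[D(x)|\G_k]\Bigr]m(\dd x)\lesssim a_k\Bigl(\beta+\frac{\sqrt{k+1}}N\Bigr).
\]
Hence
\begin{equation}\label{eq:ak}
a_k\lesssim\beta+\frac{\sqrt{k+1}}N .
\end{equation}
It remains to show that $\beta\lesssim1/N$. By exchangeability and the centering of $Q$,
\begin{equation}\label{eq:meanD}
\E_PD(x)=2\int Q(x,y)\bigl(f_0(y)-1\bigr)m(\dd y)+3\,\frac{N-2}{N-1}\,\E_PS(x,x^1,x^N).
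\end{equation}

\medskip\noindent\emph{Step 2: The triple term.}
Apply \eqref{eq:stein} with $\varphi=S(x,x^1,x^N)$. Under $\bar P$, the pair $(x^1,x^N)$ has law $(f_0m)\otimes m$. The function $R^{-3}$ has a bounded integral in two of its three points, and $f_0\le e^2+|f_0-\hat f_0|$. So $\|\varphi\|_{L^{3/2}(\bar P)}\lesssim1$. By symmetry of $Z$ and \eqref{eq:mom},
\[
|\E_P[\varphi Z]|=\frac1{NN'}\bigl|\E_P\bigl[U_2(S(x,\cdot,\cdot))Z\bigr]\bigr|\lesssim N^{-3/2}\sqrt{\log N}.
\]
Lemma~\ref{lem:S} gives $\|S(x,\cdot,z)\|_*\lesssim\rho(x,z)^{-1}$. By symmetry of $D(z)$ and Proposition~\ref{prop:moments},
\[
\bigl|\E_{\bar P}[\varphi D(x^N)]\bigr|=\biggl|\int\E_P\Bigl[D(z)\,\frac1{N'}\sum_{j<N}S(x,x^j,z)\Bigr]m(\dd z)\biggr|\lesssim\frac1N\int\frac{\dd z}{\rho(x,z)}\lesssim\frac1N .
\]
Thus the last term of \eqref{eq:meanD} is $O(1/N)$, uniformly in $x$.

\medskip\noindent\emph{Step 3: Smooth test functions.}
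We claim that for every smooth $\psi$,
\begin{equation}\label{eq:weak}
\biggl|\int\psi\,(f_0-1)\dd m\biggr|\lesssim\frac{\|\psi\|_{C^2}}N .
\end{equation}
Solve $\partial_s\psi_s+A_1\psi_s=0$ backward from $\psi_t=\psi-\int\psi\dd m$. The second expression in \eqref{eq:A} shows that $A_1$ is bounded on $C^n(\T^2)$ for every $n$. So $\psi_s$ is smooth and centered, and $\|\psi_s\|_{C^2}\lesssim\|\psi\|_{C^2}$. By \eqref{eq:gen} with $n=1$,
\[
\E_{P_t}U_1(\psi_t)=\frac1{N'}\int_0^t\E_{P_s}U_2(\Pi B_b\psi_s)\dd s .
\]
By \eqref{eq:sym}, $|\Sym B_b\psi_s|\lesssim\|\psi\|_{C^2}$. The right side is therefore $O(\|\psi\|_{C^2})$ by \eqref{eq:mom}, and \eqref{eq:weak} follows.

\medskip\noindent\emph{Step 4: The pair term.}
Let $\varepsilon\in(0,1/2)$, and split $Q(x,\cdot)$ with the cutoff $\chi(|x-\cdot|/\varepsilon)$. The part near $x$ is bounded and has $L^2$ norm $\lesssim\varepsilon$. The other part has $C^2$ norm $\lesssim\varepsilon^{-2}$. From \eqref{eq:meanD}, Step~2 and \eqref{eq:weak}, we obtain
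\[
\beta\lesssim\varepsilon a_0+\varepsilon^{-2}N^{-1},
\]
with a constant independent of $\varepsilon$. By \eqref{eq:ak}, $a_0\lesssim\beta+1/N$. Fixing $\varepsilon$ small enough, we get $\beta\lesssim1/N$. Now \eqref{eq:chain} and \eqref{eq:ak} give $H^{k+1}-H^k\lesssim(k+1)/N^2$, and summing over $k$ proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

Here $c_1,c_2,\dots$ are positive constants that may depend on $t$, and $N$ is large.

\medskip\noindent\emph{Step 1: The pair corrector does not vanish.}
Let $Q^0$ solve the first equation of \eqref{eq:QS} with $\phi$ in place of $\phi^\delta$, in the Banach space of bounded functions that are continuous off the diagonal. The function $Q^0$ does not depend on $N$. The operators $A_1$ and $A_2$ are bounded on $L^2$ by Schur's test, so \eqref{eq:phidiff} gives $\|Q_t-Q^0_t\|_{L^2}\lesssim\delta$.

Suppose that $Q^0_t=0$ for some $t>0$. Then
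\[
\int_0^t\phi_s\dd s=-\int_0^t(A_1+A_2)Q^0_s\dd s .
\]
By \eqref{eq:A} and dominated convergence, the right side is continuous on all of $(\T^2)^2$, including the diagonal. Set
\[
\Gamma(x,y)=\int_0^tG(\Psi_sx-\Psi_sy)\dd s=\frac{\gamma t}{2\pi}\log|x-y|+O(1),\qquad v=\nabla^\perp\ell .
\]
Since $\Psi_s$ preserves area, $\int_0^tb_s\dd s$ equals $\nabla_x^\perp\Gamma$ plus a smooth function. Hence $\int_0^t\phi_s\dd s$ equals $-\frac12L$ plus a smooth function, where
\[
L(x,y)=\bigl(v(x)\cdot\nabla_x+v(y)\cdot\nabla_y\bigr)\Gamma(x,y).
\]
So $L$ extends continuously to the diagonal.

Let $\theta_\tau$ be the flow of $v$. For $x\ne y$,
\[
\Gamma(\theta_\tau x,\theta_\tau y)-\Gamma(x,y)=\int_0^\tau L(\theta_\sigma x,\theta_\sigma y)\dd\sigma .
\]
Take $y=x+\varepsilon z$ with $|z|=1$, and let $\varepsilon\to0$. We obtain
\[
\frac{\gamma t}{2\pi}\log|\nabla\theta_\tau(x)z|=\int_0^\tau L(\theta_\sigma x,\theta_\sigma x)\dd\sigma+O(1),
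\]
uniformly in $\tau$, $x$ and $z$. The integral does not depend on $z$, so the ratio of the singular values of $\nabla\theta_\tau(x)$ is uniformly bounded. As $\det\nabla\theta_\tau=1$, the matrices $\nabla\theta_\tau(x)$ are uniformly bounded. This contradicts Proposition~\ref{prop:growth}. Therefore $\|Q_t\|_{L^2}\ge c_1$.

\medskip\noindent\emph{Step 2: The global entropy.}
Let $F_2=U_2(Q)/N'$. By \eqref{eq:exp}, \eqref{eq:int} and \eqref{eq:mom},
\begin{equation}\label{eq:quad}
\log h=c+F_2+\OO\bigl(\sqrt{N^{-1}\log N}\bigr).
\end{equation}
We have $\E_MF_2=0$ and $\E_MF_2^2=2(N/N')\|Q\|^2_{L^2(m^{\otimes2})}$. Hence $\E_M(\log h)^2\ge c_2$, while $\E_M(\log h)^4\lesssim1$ by \eqref{eq:renyi}. The Paley--Zygmund inequality gives $M(|\log h|\ge c_3)\ge c_3$, and therefore
\[
H^N=\E_M\Phi(h)\ge c_4 .
\]

\medskip\noindent\emph{Step 3: The marginals.}
Taking expectations in \eqref{eq:logh} gives $H^N=N\int\ell\,(1-f_0)\dd m$. So $\|f_0-1\|_{L^1(m)}\ge c_5/N$, and Pinsker's inequality settles the case $k=1$.

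For $k\ge2$, subtract the expectations of \eqref{eq:quad} under $P$ and under $M$. Since $\E_M\log h\le0$,
\[
N\,\E_PQ(x^1,x^2)=\E_PF_2=H^N-\E_M\log h+o(1)\ge\frac{c_4}2 .
\]
Apply the Donsker--Varadhan inequality to the $k$-marginal of $P$, with the test function $\frac\eta N\sum_{i\ne j\in[k]}Q(x^i,x^j)$. For small $\eta>0$, the exponential estimate \eqref{eq:JW} below gives
\[
H^k\ge\eta\,\frac{c_4}2\,\frac{k(k-1)}{N^2}-C\eta^2\frac{k^2}{N^2}.
\]
A small fixed $\eta$ completes the proof. \qed

\section{Other technical results}\label{sec:tools}

\subsection{R\'enyi divergences}

We use the exponential estimate of Jabin and Z.~Wang \cite[Theorem~4]{JW}, in the form stated in \cite[Section~4.2]{Wang}. There is a universal constant $C_{\mathrm{JW}}$ such that, if $\psi$ is a centered function of two points with $C_{\mathrm{JW}}\|\psi\|_{L^\infty}^2\le1/2$, then for all $k\in[N]$,
\begin{equation}\label{eq:JW}
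\log\int\exp\biggl(\frac1N\sum_{i\ne j\in[k]}\psi(x^i,x^j)\biggr)\dd m^{\otimes k}\le6C_{\mathrm{JW}}\|\psi\|^2_{L^\infty}\frac{k^2}{N^2}.
\end{equation}
The following proof uses a time-dependent exponent, as in Gross's argument for hypercontractivity \cite{Gross}.

\begin{prop}\label{prop:renyi}
There is $\lambda>0$, depending only on $\gamma$, $m_0$ and $T$, such that $\int h_t^{1+\lambda}\dd M\le e$ and $\int h_t^{-\lambda}\dd M\le e$ for all $N\ge2$ and $t\in[0,T]$.
\end{prop}

\begin{proof}
Let $W_t=U_2(\phi_t)/N'$. Since $\phi$ is bounded and centered, \eqref{eq:JW} provides $\eta>0$ such that $\log\int e^{\pm\eta W_t}\dd M\le1$ for all $N$ and $t$. Let $\alpha(t)>0$ solve $\eta\alpha'=-\alpha(1+\alpha)$ with $\alpha(0)=1$, and put
\[
\Theta(t)=\int h_t^{1+\alpha(t)}\dd M=\E\bigl[h_t(Y_t)^{\alpha(t)}\bigr].
\]
By \eqref{eq:dlogh},
\[
\Theta'=\int h^{1+\alpha}(\alpha'\log h-\alpha W)\dd M .
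\]
The Donsker--Varadhan inequality for the probability measure $h^{1+\alpha}M/\Theta$ gives
\[
-\eta\int h^{1+\alpha}W\dd M\le(1+\alpha)\int h^{1+\alpha}\log h\dd M-\Theta\log\Theta+\Theta .
\]
By the choice of $\alpha$, it follows that $\Theta'\le\frac\alpha\eta\Theta(1-\log\Theta)$. As $\Theta(0)=1$, we get $\Theta\le e$. Jensen's inequality yields the first bound with $\lambda=\alpha(T)$.

For the second bound, fix $t$ and apply the same argument to the system with kernel $-b_{t-s}$, $s\in[0,t]$, started from $M$. Let $\mathbf Y$ be the map $Y_0\mapsto Y_t$. The law of the reversed system at time $t$ is the image of $M$ under $\mathbf Y^{-1}$, and its density with respect to $M$ is $1/(h_t\circ\mathbf Y)$. Hence
\[
\int h_t^{-\lambda}\dd M=\int h_t^{-1-\lambda}\dd P_t=\int(h_t\circ\mathbf Y)^{-1-\lambda}\dd M\le e .\qedhere
\]
\end{proof}

\subsection{Moments of $U$-statistics}

The next bound is in the spirit of the moment inequalities of \cite{GLZ}. It takes a simple form because a square of side $\delta$ contains $O(1)$ particles on average.

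\begin{prop}\label{prop:moments}
For $1\le n\le4$, $q<\infty$ and any bounded function $f$ of $n$ points,
\[
\|U_n(\Pi f)\|_{L^q(M)}\lesssim N^{n/2}\|f\|_* .
\]
The same holds if the indices in $U_n$ are restricted to $[N-1]$.
\end{prop}

\begin{proof}
Divide $\T^2$ into $\lceil2/\delta\rceil^2$ equal squares. Each has diameter at most $\delta$ and $m$-measure at most $C/N$. Let $\bar f(\Delta_1,\dots,\Delta_n)$ be the essential supremum of $|f|$ on a product of squares. Then $\|\bar f\|_{\ell^2}\lesssim N^{n/2}\|f\|_*$. By the Cauchy--Schwarz inequality, applying $\pi_i$ to $f$ increases $\|\bar f\|_{\ell^2}$ by at most a constant factor. It thus suffices to show that $\E_MU_n(f)^q\lesssim\|\bar f\|^q_{\ell^2}$ for centered $f$ and even $q$.

Expand the power. A term vanishes unless each index that occurs does so in at least two of the $q$ factors. Group the remaining terms according to the pattern of coincidences among their indices. The number of patterns depends only on $n$ and $q$. A pattern with $v$ distinct indices accounts for at most $N^v$ terms, and each of these is bounded by
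\[
\Bigl(\frac CN\Bigr)^v\sum_{\Delta_1,\dots,\Delta_v}\ \prod_{a=1}^q\bar f\bigl((\Delta_i)_{i\in I_a}\bigr).
\]
Here $I_a$ is an ordered list of $n$ distinct elements of $[v]$, and every $i\in[v]$ belongs to at least two lists.

Sum over $\Delta_1$ first. By the Cauchy--Schwarz inequality and $\|\cdot\|_{\ell^\infty}\le\|\cdot\|_{\ell^2}$, we get an upper bound by replacing each factor that contains $\Delta_1$ by its $\ell^2$ norm in that variable. Repeating this for $\Delta_2,\dots,\Delta_v$ bounds the whole sum by $\|\bar f\|^q_{\ell^2}$.
\end{proof}

\subsection{Self-normalized sums}

We include the proof of the following standard bound; see \cite{dlPLS} for the general theory.

\begin{prop}\label{prop:self}
Let $\xi_1,\dots,\xi_n$ be i.i.d.\ with mean zero and variance $\sigma^2<\infty$, and let $\Sigma^2=\sum_j\xi_j^2+n\sigma^2$. Then for all $a\ge2$,
\[
\mathbb P\Bigl(\Bigl|\sum_j\xi_j\Bigr|>a\Sigma\Bigr)\le4e^{-(a-2)^2/16}.
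\]
\end{prop}

\begin{proof}
Let $\xi'$ be an independent copy of $\xi$, and put $\zeta_j=\xi_j-\xi'_j$. By Markov's inequality, with probability at least $1/2$ we have both $|\sum_j\xi'_j|\le2\sigma\sqrt n$ and $\sum_j\xi_j'^2\le4n\sigma^2$. If in addition $|\sum_j\xi_j|>a\Sigma$, then
\[
\Bigl|\sum_j\zeta_j\Bigr|>(a-2)\Sigma\ge\frac{a-2}{\sqrt8}\Bigl(\sum_j\zeta_j^2\Bigr)^{1/2}.
\]
The $\zeta_j$ are independent and symmetric. Conditioning on their absolute values and applying Hoeffding's inequality, we find that this event has probability at most $2e^{-(a-2)^2/16}$.
\end{proof}

\subsection{Growth of Hamiltonian flows}

The last statement is an elementary case of Polterovich's growth estimates \cite{Polterovich}. As there, the proof compares the actions of two fixed points.

\begin{prop}\label{prop:growth}
Let $\ell$ be smooth and non-constant on $\T^2$, and let $\theta_\tau$ be the flow of $v=\nabla^\perp\ell$. Then $\sup_{\tau\ge0}\|\nabla\theta_\tau\|_{L^\infty}=\infty$.
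\end{prop}

\begin{proof}
Lift the flow to $\R^2$. Join a minimum point of $\ell$ to a maximum point by a segment, and let $(\sigma_1,\sigma_2)(\tau,s)$, $s\in[0,1]$, be its image under $\theta_\tau$. The field $v$ vanishes at both endpoints, so they stay fixed. An integration by parts gives
\[
\frac{\dd}{\dd\tau}\int_0^1\sigma_1\,\partial_s\sigma_2\dd s=\int_0^1\bigl(v_1(\sigma)\,\partial_s\sigma_2-v_2(\sigma)\,\partial_s\sigma_1\bigr)\dd s=\min\ell-\max\ell\ne0 .
\]
If $\nabla\theta_\tau$ were uniformly bounded, these curves would have fixed endpoints and bounded length. The integral $\int_0^1\sigma_1\,\partial_s\sigma_2\dd s$ would then stay bounded, which is a contradiction.
\end{proof}

\end{document}
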